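\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{parskip}
\usepackage[margin=1.2in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\vT}{\vec{T}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Aut}{Aut}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\title[Graphs of free and surface groups]{Abstract commensurability classification of balanced graphs of free and surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

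\begin{document}

\begin{abstract}
Let $\cB$ denote the class of balanced groups that split as finite graphs of free groups and closed hyperbolic surface groups over cyclic subgroups. This class contains every geometric amalgam of free groups and every amalgam of two closed hyperbolic surface groups over $\Z$. We classify the groups in $\cB$ up to abstract commensurability. Outside three exceptional classes, the complete invariant of a one-ended group is a finite labeled graph, obtained from the coarsest coloring of the JSJ tree that satisfies certain local conditions. If the tree has no rigid vertices, the invariant is numerical, and it can be computed and compared in polynomial time. In particular, we solve the commensurability problem for all geometric amalgams of free groups and for the non-hyperbolic surface group amalgams of Hruska--Stark--Tran.
\end{abstract}

\maketitle

\section{Introduction}

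Two groups are {\it abstractly commensurable} if a finite-index subgroup of one is isomorphic to a finite-index subgroup of the other. For finitely generated groups this relation implies quasi-isometry, and amalgams of surface groups are among the simplest groups for which it is strictly finer. Stark \cite{stark}, building on work of Crisp--Paoluzzi \cite{crisppaoluzzi} and Malone \cite{malone}, studied the fundamental groups of two closed orientable hyperbolic surfaces glued along an essential simple closed curve in each. These groups form one quasi-isometry class, and she proved that four Euler characteristics, taken up to scale, form a complete commensurability invariant.

Dani--Stark--Thomas \cite{dst} extended the classification to the geometric amalgams of free groups whose JSJ graph is a tree of diameter at most four. For arbitrary geometric amalgams the problem is recorded as open in \cite{stark2}, where necessary conditions are given. It is also recorded as open by Hruska--Stark--Tran \cite{hst} for the non-hyperbolic groups obtained by gluing two surfaces along powers of simple closed curves.

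In this paper, we solve both problems, and we remove the hypothesis that the curves are simple. A torsion-free group is {\it balanced} if a relation $tz^mt^{-1}=z^n$ with $z\neq 1$ forces $|m|=|n|$. Let $\cB$ be the class of balanced fundamental groups of finite graphs of groups whose vertex groups are finitely generated free groups or closed hyperbolic surface groups and whose edge groups are cyclic. A graph of groups of this form is balanced whenever it is hyperbolic or CAT$(0)$. In particular, $\cB$ contains every amalgam of two closed hyperbolic surface groups over $\Z$, hence the whole class $\mathcal{C}$ defined in \cite[Section 2]{stark}.

\subsection{Abstract commensurability classification}

We begin with two special cases, which can be stated without JSJ theory.

A {\it surface amalgam} is a connected space $X$ built from finitely many circles, called {\it branch curves}, and finitely many compact surfaces with negative Euler characteristic and non-empty boundary. Each boundary component is glued homeomorphically to a branch curve, and at least three are glued to each branch curve. The group $\pi_1(X)$ is a {\it geometric amalgam of free groups} \cite{lafont}. Color the branch curves and the surfaces of $X$, using different colors for the two kinds. Call the coloring {\it equitable} if the following hold.
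\begin{enumerate}[(i)]
\item For a curve of color $i$, the number $m_{ij}$ of boundary components of surfaces of color $j$ glued to it depends only on $i$ and $j$.
\item The curves can be given positive lengths so that, for a surface $S$ of color $j$, the total length of the boundary components of $S$ glued to curves of color $i$, divided by $|\chi(S)|$, depends only on $i$ and $j$.
\end{enumerate}

{\bf Corollary \ref{amalgams}.} {\it Every surface amalgam $X$ has a unique coarsest equitable coloring. Let $(m_{ij})$ be its matrix, and let $w_j$ be the fraction of $\chi(X)$ carried by the surfaces of color $j$. Two surface amalgams have abstractly commensurable fundamental groups if and only if, up to reindexing, they have the same $(m_{ij})$ and $(w_j)$. This can be decided in polynomial time.}

Next, let $G=\pi_1(S)*_{\la a^m=b^n\ra}\pi_1(S')$, where $m,n\geq1$ and $a$ and $b$ are essential simple closed curves on closed orientable hyperbolic surfaces $S$ and $S'$. If $a$ separates, let $k_1,k_2$ be the absolute values of the Euler characteristics of its two sides. Otherwise, let $k_1=k_2=|\chi(S)|/2$. Define $k_3,k_4$ from $b$ in the same way. Writing $\delta_x$ for the unit mass at $x\in\R$, set
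\[
\nu_G=\tfrac1m\left(\delta_{mk_1}+\delta_{mk_2}\right)+\tfrac1n\left(\delta_{nk_3}+\delta_{nk_4}\right).
\]

{\bf Corollary \ref{powers}.} {\it Two groups $G$ and $G'$ of this form are abstractly commensurable if and only if a dilation $x\mapsto tx$ with $t>0$ carries $\nu_G$ to $\nu_{G'}$.}

When all exponents equal one, this is the main theorem of \cite{stark}.

For the general statement, let $\cB_1$ consist of the one-ended groups in $\cB$ that are not abstractly commensurable to a closed hyperbolic surface group, to $\Z^2$, or to $\Z\times F_2$. A group $G\in\cB_1$ acts on a canonical JSJ tree. In Definition \ref{equitable} we extend the notion of an equitable coloring to an oriented version $\vT$ of this tree. The coarsest equitable coloring determines a finite graph $\cM(G)$, labeled by rational numbers and, at rigid vertices, by colored line patterns.

{\bf Theorem \ref{classification}.} {\it Each group in $\cB_1$ has a unique coarsest equitable coloring, and its colors are the orbits of the abstract commensurator. For $G_1,G_2\in\cB_1$, the following are equivalent.
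\begin{enumerate}[(a)]
\item $G_1$ and $G_2$ are abstractly commensurable.
\item $\cM(G_1)\cong\cM(G_2)$.
\item Some equitable coloring of $\vT_1\sqcup\vT_2$ has a color that appears in both $\vT_1$ and $\vT_2$.
\end{enumerate}}

Theorem \ref{freeproducts} reduces the case of infinitely many ends to the one-ended case, which completes the classification within $\cB$.

\subsection{Relation to earlier work}

Condition (i) above defines the degree refinement of Leighton \cite{leighton}. Malone \cite{malone} adapted it, following Behrstock--Neumann \cite{behrstockneumann}, to classify geometric amalgams up to quasi-isometry. Linear systems were used to study commensurability of right-angled Artin groups by Casals-Ruiz--Kazachkov--Zakharov \cite{ckz}. The new ingredients here are condition (ii), in which the lengths are unknowns, and an averaging argument that produces these lengths from the commensurator.

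For groups with no quadratically hanging vertices, Taam--Touikan \cite{taamtouikan} and Shepherd--Woodhouse \cite{sw} proved quasi-isometric rigidity theorems. The first treats hyperbolic groups whose rigid vertex groups are closed surface groups. The second treats groups hyperbolic relative to virtually abelian subgroups whose rigid vertex groups are virtually free. Our construction of common covers follows the plan of \cite{sw}: color oriented edges, build local covers whose boundaries are distributed as a product, and adjust lengths by omnipotence. We use their version of Leighton's theorem at free rigid vertices. The ratios of lengths at rigid vertices play the role of the stretch factors of Cashen--Martin \cite{cashenmartin}.

We note two limits of our results. We do not treat unbalanced groups; that case includes the commensurability problem for generalized Baumslag--Solitar groups, which is open (see \cite{tao}). Also, although the classification allows rigid vertices, we give an algorithm only when there are none.

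\subsection{Outline}

Section 2 describes the JSJ tree and collects the results we quote. Section 3 contains the classification within $\cB_1$. In Section 4, we compute the invariant, deduce the two corollaries, and treat free products.

\section{The JSJ tree of a group in $\cB_1$}

A {\it commensuration} from $G_1$ to $G_2$ is an isomorphism between finite-index subgroups of $G_1$ and $G_2$. A statement holds for {\it sufficiently divisible} $N$ if it holds for all positive multiples of some integer. The class $\cB$ is closed under passing to finitely generated subgroups, since such a subgroup acts cocompactly on a subtree of the Bass--Serre tree with finitely generated stabilizers.

\subsection{The tree of cylinders}

The following is a summary of standard JSJ theory in our setting.

\begin{prop}\label{jsj} {\it Each $G\in\cB_1$ acts minimally and cocompactly on a non-trivial tree $T$ with infinite cyclic edge stabilizers. Every edge joins a vertex of the first kind below to a vertex of the second or third kind.
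\begin{enumerate}
\item At a {\rm cylinder vertex} $v$, some $z\neq1$ lies in all incident edge groups, $\la z\ra$ is normal in $G_v$, and $G_v$ has a finite-index subgroup $\la z\ra\times F$ with $F$ free of finite rank, possibly $0$ or $1$. Edge groups at distinct cylinder vertices intersect trivially.
\item At a {\rm surface vertex} $v$, the group $G_v$ is the fundamental group of a compact surface of negative Euler characteristic. The incident edge groups are the conjugates of the boundary subgroups, each occurring once.
\item At a {\rm rigid vertex} $v$, the group $G_v$ is a non-abelian free group or a closed hyperbolic surface group, and the incident edge groups are distinct maximal cyclic subgroups. The vertex is not as in {\rm (2)}, and $G_v$ has no free or cyclic splitting relative to the incident edge groups.
\end{enumerate}
A commensuration between groups in $\cB_1$ induces a unique equivariant isomorphism of their trees, and this isomorphism preserves the three kinds of vertices.}
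\end{prop}

\begin{proof}
Take a JSJ tree for $G$ over infinite cyclic subgroups, and let $T$ be its tree of cylinders; see \cite{gl} and \cite[Section 2]{sw}. The tree $T$ has a vertex for each commensurability class of edge groups and a vertex for each non-cyclic vertex group of the JSJ tree. Such a vertex group is either quadratically hanging or elliptic in every cyclic splitting of $G$. In the first case it is as in (2), since $G$ is one-ended and is not a surface group. In the second case it is a finitely generated subgroup of a free or surface group, and a relative splitting of it would extend to a splitting of $G$. Passing to $T$ replaces the incident edge groups by the maximal cyclic subgroups containing them. This gives (2) and (3).

The stabilizer of a cylinder acts cocompactly on that cylinder with infinite cyclic stabilizers. Choose $z\neq1$ lying in a representative of each of the finitely many conjugacy classes of incident edge groups. Since $G$ is balanced, we may replace $z$ by a power so that each member of a finite generating set of $G_v$ conjugates $z$ to $z^{\pm1}$. Then $\la z\ra$ is normal and lies in every incident edge group. The quotient $G_v/\la z\ra$ is virtually free, and a central extension of a free group splits. This gives (1).

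If $T$ were a point, $G$ would lie in one of the three excluded classes. The last assertion follows from the quasi-isometry invariance of the tree of cylinders and of quadratically hanging vertices \cite{papasoglu}, \cite[Section 2.3 and Theorem 2.8]{sw}.
\end{proof}

Cylinder vertex groups have Euler characteristic zero, and the other vertex groups have negative Euler characteristic. Hence $\chi(G)<0$.

\subsection{Orientations, lengths, and colorings}

An {\it orientation} of an edge $e$ is a choice of generator $z_e$ of $G_e$. An orientation of a cylinder vertex is an orientation of all incident edges so that any two of the $z_e$ have a common positive power. An orientation of a surface vertex is the orientation of all incident edges induced by an orientation of the universal cover of the surface. Each of these objects has two orientations.

Let $\vT$ be the graph whose edges are the oriented edges of $T$, and whose vertices are the oriented cylinder vertices, the oriented surface vertices, and the rigid vertices. Let $\iota$ be the involution of $\vT$ that reverses all orientations. No element of $G$ takes an edge $e$ to $\iota e$, since $G_e$ is abelian. An isomorphism between fundamental groups of compact surfaces that preserves the boundary subgroups is induced by a homeomorphism. So commensurations act on $\vT$, and they commute with $\iota$.

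Unless stated otherwise, vertices, edges, and stabilizers now refer to $\vT$. We write $E(v)$ for the set of edges at $v$. If $v$ is a surface vertex, then $G_v$ is the fundamental group of an oriented surface with set of boundary components $G_v\bs E(v)$.

A {\it length function} is a real-valued function $\ell$ on the non-trivial elements of edge groups satisfying $\ell(z^n)=|n|\ell(z)$. It is {\it positive} if it takes values in $\Q_{>0}$, and {\it invariant} if it is invariant under conjugation by $G$. By Proposition \ref{jsj}(1), an invariant length function amounts to a choice of one number for each cylinder vertex of $G\bs T$. We write $\ell(e)=\ell(z_e)$.

Let $K\leq G_v$ have finite index. A {\it boundary circle} of $K$ is an orbit $Kf\in K\bs E(v)$, and it {\it lies over} the orbit $G_vf$. Its {\it generator} is the least positive power of $z_f$ in $K$, which is defined up to conjugacy in $K$. Its {\it length} is the length of the generator. Counting double cosets shows that, for invariant $\ell$,
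\begin{equation}\label{degree}
\text{the boundary circles of $K$ over $e$ have total length } [G_v:K]\,\ell(e).
\end{equation}

A {\it coloring} of $\vT$ is a $G$-invariant partition of the vertices and edges into {\it colors} such that:
\begin{itemize}
\item each color consists of edges or of vertices of a single kind;
\item edges of the same color have endpoints of the same colors;
\item $\iota$ permutes the colors.
\end{itemize}
We define colorings of, and length functions on, a disjoint union $\vT_1\sqcup\vT_2$ in the same way, with $G_i$ acting on $\vT_i$. For an edge color $\eps$, set
\[
\ell_\eps(v)=\sum_{e\in G_v\bs(E(v)\cap\eps)}\ell(e),\qquad \ell(v)=\sum_\eps\ell_\eps(v).
\]
If $v$ is not a cylinder vertex, the {\it density} of $\eps$ at $v$ is
\[
d^\ell_\eps(v)=\frac{\ell_\eps(v)}{|\chi(G_v)|}.
\]
By (\ref{degree}), the density can be computed in any finite-index subgroup of $G_v$.

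If $v$ is a cylinder vertex, choose $K=\la z\ra\times F$ as in Proposition \ref{jsj}(1). Every boundary circle of $K$ has generator $z$, after inverting $z$ if necessary. Let $n$ be the number of these circles and $n_\eps$ the number of color $\eps$. Define
\[
\beta(v)=\frac{\chi(F)}{n},\qquad p_\eps(v)=\frac{n_\eps}{n}.
\]
A finite-index subgroup of $K$ has the same form, and passing to it multiplies $\chi(F)$ and all $n_\eps$ by the same factor. So $\beta$ and $p_\eps$ are independent of $K$, and they are preserved by color-preserving commensurations. By (\ref{degree}), $\ell_\eps(v)=p_\eps(v)\ell(v)$ for every invariant $\ell$. If $G_v$ is cyclic, $1/\beta(v)$ is the valence of $v$.

\subsection{Rigid vertices}

For a rigid vertex $v$, identify each $e\in E(v)$ with the ordered pair of fixed points of $z_e$ in $\partial G_v$. An {\it equivalence} from $v$ to a rigid vertex $v'$, possibly of another group, is a homeomorphism between the boundaries of their stabilizers that is induced by a quasi-isometry and carries $E(v)$ onto $E(v')$. A commensuration taking $v$ to $v'$ induces an equivalence. Let $\Aut(v)$ be the group of self-equivalences of $v$; it contains $G_v$.

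\begin{thm}\label{model} (\cite{cashenmacura}, \cite{cashen}, \cite[Theorem 4.6]{hagentouikan}; see \cite[Section 2]{sw}) {\it For each equivalence class of rigid vertices with free stabilizer, there is a locally finite tree $Y$ with a family of lines that has the following properties. For each $v$ in the class, $G_v$ acts freely and cocompactly on $Y$, and the lines are the axes of the incident edge groups. Every equivalence between members of the class is induced by an automorphism of $Y$.}
\end{thm}

The analogue for surface groups is known (compare \cite{taamtouikan}), and we include a short proof.

\begin{lemma}\label{discrete} {\it If $v$ is rigid and $G_v$ is a closed surface group, then $G_v$ has finite index in $\Aut(v)$.}
\end{lemma}

\begin{proof}
Represent the incident edge groups by closed geodesics on a hyperbolic surface. The complementary regions are disks, since otherwise an essential two-sided simple closed curve in one of them would give a relative splitting. So the lifts of these geodesics form a locally finite family of lines in $\mathbb{H}^2$ with connected union. Distinct lines have no endpoint in common.

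The lines crossing a given line $L$ fall into finitely many orbits under the stabilizer of $L$. Hence their endpoints on one side of $L$ are ordered like $\Z$. Suppose $f\in\Aut(v)$ fixes the four endpoints of two crossing lines. Then $f$ preserves the orientation of the circle, so it fixes the endpoints of every line that crosses either of them. By connectedness, $f$ fixes the endpoints of all lines. These are dense, so $f=1$. Thus $\Aut(v)$ acts freely on the pairs of crossing oriented lines, and $G_v$ has finitely many orbits on this set.
\end{proof}

Fix one tree $Y$ for each equivalence class in Theorem \ref{model}. Let $v$ be rigid, $e\in E(v)$, and $1\neq z\in G_e$. If $G_v$ is free, let $\lambda_v(z)$ be the translation length of $z$ on $Y$. Otherwise, let $\lambda_v(z)$ be the index of $\la z\ra$ in the stabilizer of $e$ in $\Aut(v)$. In both cases $\lambda_v(z^n)=|n|\lambda_v(z)$, and $\lambda_v(z)=\lambda_{v'}(z')$ whenever an equivalence conjugates $z$ to $z'$. We write $\lambda(e)=\lambda_v(z_e)$, and we define $d^\lambda_\eps(v)$ as before.

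We use two results to build finite covers. The first is Leighton's theorem for graphs with colored fins.

\begin{thm}\label{fins} (\cite[Theorem 4.7]{sw}) {\it Let $Y$ be a locally finite tree with a locally finite family of lines, and color the oriented lines. Suppose the group $A$ of color-preserving automorphisms is transitive on the oriented lines of each color. Let $H_1,H_2\leq A$ act freely and cocompactly, so that the lines project to colored oriented closed curves in $H_i\bs Y$. Then there is a finite, possibly disconnected, common cover of $H_1\bs Y$ and $H_2\bs Y$ in which the two families of curves have the same elevations, with the same colors. Moreover, if $s_i$ is an oriented curve of color $\eps$ in $H_i\bs Y$, the common elevations of $s_1$ and $s_2$ have total length $t_\eps|s_1||s_2|$, where $t_\eps$ depends only on $\eps$.}
\end{thm}

The second is omnipotence, due to Wise for free groups and proved for surface groups in \cite{wilton}.

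\begin{thm}\label{omnipotence} (\cite{wise}, \cite{wilton}) {\it Let $H$ be a finitely generated free group or a closed orientable hyperbolic surface group. Let $h_1,\dots,h_r\in H$ be non-trivial elements, no two of which have conjugate non-trivial powers. There is an integer $M\geq 1$ so that, for all $n_1,\dots,n_r\geq1$, some finite quotient of $H$ gives $h_i$ order $Mn_i$ for every $i$.}
\end{thm}

\begin{corollary}\label{lengthN} {\it Let $v$ be a surface or rigid vertex, let $K\leq G_v$ have finite index, and let $\ell$ be positive and invariant. For sufficiently divisible $N$, there is a finite-index subgroup of $K$ all of whose boundary circles have length $N$.}
\end{corollary}

\begin{proof}
We may assume $K$ is free or an orientable surface group. Apply Theorem \ref{omnipotence} to generators $h_i$ of the boundary circles, taking only one from each pair exchanged by $\iota$. Take the kernel of a finite quotient in which $h_i$ has order $N/\ell(h_i)$.
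\end{proof}

\section{Abstract commensurability classes within $\cB_1$}

\subsection{Statement of the classification and outline of the proof}

\begin{defn}\label{equitable}
A coloring of $\vT$, or of $\vT_1\sqcup\vT_2$, is {\it equitable} if there is a positive invariant length function $\ell$ so that the following hold for every edge color $\eps$.
\begin{enumerate}[(E1)]
\item For a cylinder vertex $v$, the numbers $\beta(v)$ and $p_\eps(v)$ depend only on the color of $v$.
\item For a surface vertex $v$, the density $d^\ell_\eps(v)$ depends only on the color of $v$.
\item If $v$ and $v'$ are rigid vertices of the same color, there is an equivalence from $v$ to $v'$ that preserves the colors of edges. It can be chosen to take any given edge at $v$ to any given edge of the same color at $v'$.
\item For an edge $e$ at a rigid vertex, the ratio $\ell(e)/\lambda(e)$ depends only on the color of $e$.
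\end{enumerate}
\end{defn}

An equitable coloring is {\it coarsest} if every equitable coloring refines it. The {\it commensurator coloring} of $\vT$ gives two vertices or edges the same color when some commensuration from $G$ to itself takes one to the other.

\begin{defn}\label{invariant}
Let $\cM(G)$ be the finite graph whose vertices and edges are the colors of the coarsest equitable coloring of $\vT$, together with the involution $\iota$ and the following labels.
\begin{itemize}
\item A cylinder color $\gamma$ is labeled by $\beta(\gamma)$ and the numbers $p_\eps(\gamma)$.
\item A surface or rigid color $\sigma$ is labeled by its kind and by
\[
\omega(\sigma)=\frac{1}{|\chi(G)|}\sum_{v\in G\bs\sigma}|\chi(G_v)|.
\]
\item A rigid color is also labeled by the class of any of its vertices under equivalences that preserve the colors of edges.
\end{itemize}
An isomorphism $\cM(G_1)\to\cM(G_2)$ is a graph isomorphism that commutes with $\iota$ and preserves the labels, once it is used to identify the two sets of colors.
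\end{defn}

By Theorem \ref{model}, the last label of a free rigid vertex is the isomorphism type of the tree $Y$ with its colored lines.

\begin{thm}\label{classification} {\it For each group in $\cB_1$, the commensurator coloring is the coarsest equitable coloring. For $G_1,G_2\in\cB_1$, the following are equivalent.
\begin{enumerate}[(a)]
\item $G_1$ and $G_2$ are abstractly commensurable.
\item $\cM(G_1)\cong\cM(G_2)$.
\item Some equitable coloring of $\vT_1\sqcup\vT_2$ has a color that appears in both $\vT_1$ and $\vT_2$.
\end{enumerate}}
\end{thm}

The proof has three steps.
\begin{enumerate}
\item Average length functions over commensurations to show that the commensurator coloring is equitable (Proposition \ref{commequitable}).
\item Given an equitable coloring, construct common covers of any two vertex spaces of the same color, with evenly distributed boundary circles (Lemma \ref{pieces}).
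\item Glue these covers to realize any coincidence of colors by a commensuration (Proposition \ref{gluing}).
\end{enumerate}

\subsection{Averaging over commensurations}

Let $g:K\to K'$ be a commensuration from $G$ to itself. For a length function $\ell$, define $g^*\ell(z)=\ell(g(z^n))/n$, where $n\geq1$ and $z^n\in K$. Elements of $G$ act in the same way, by conjugation. For an invariant length function $\ell$ and a $G$-invariant function $f$ on a set of vertices preserved by $g$ and $G$, define
\[
A_g\ell=\frac1{[G:K]}\sum_{h\in K\bs G}h^*g^*\ell,\qquad
A_gf(v)=\frac1{[G:K]}\sum_{h\in K\bs G}f(ghv).
\]
The terms do not depend on the coset representatives, and both averages are $G$-invariant. In the natural coordinates, $A_g$ acts by matrices with non-negative rational entries, and it fixes the constant functions $f$. The entry indexed by the orbits of $v$ and $gv$ is positive.

\begin{lemma}\label{average} {\it Fix a coloring of $\vT$ in which every commensuration preserves each color. Let $\eps$ be an edge color, and let $\sigma$ be the color of its non-cylinder end. Then, as functions on $\sigma$,
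\[
d_\eps^{A_g\ell}=A_g\,d_\eps^\ell .
\]
Moreover, $A_g$ preserves the sum $\sum_{v\in G\bs\sigma}|\chi(G_v)|f(v)$.}
\end{lemma}

\begin{proof}
Densities can be computed in any finite-index subgroup, so they are defined for every length function that is invariant under some finite-index subgroup of $G$. They are linear in $\ell$, and $d_\eps^{g^*\ell}(v)=d_\eps^\ell(gv)$ because $g$ is a color-preserving isomorphism. Applying this to each $gh$ proves the first claim.

For $u\in Gv$, the number of cosets $Kh$ with $Khv=Ku$ is $[G_u:K_u]$. Therefore
\[
\sum_{v\in G\bs\sigma}|\chi(G_v)|A_gf(v)
=\frac1{[G:K]}\sum_{u\in K\bs\sigma}|\chi(K_u)|f(gu)
=\frac{[G:K']}{[G:K]}\sum_{v\in G\bs\sigma}|\chi(G_v)|f(v).
\]
Since $\chi(G)\neq0$ and $K\cong K'$, the two indices are equal.
\end{proof}

\begin{prop}\label{commequitable} {\it The commensurator coloring is equitable.}
\end{prop}

\begin{proof}
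Conditions (E1) and (E3) do not involve $\ell$, and they hold because commensurations preserve $\beta$ and $p_\eps$ and induce equivalences. We construct $\ell$ on each set $\gamma\cup\iota\gamma$, where $\gamma$ is a cylinder color.

Suppose first that the vertices of $\gamma$ have rigid neighbors. Let $c\in\gamma$. For each edge $e$ from $c$ to a rigid vertex $v$, the function $\lambda_v$ on $G_e$ extends uniquely to a length function on the edge groups at $c$. These extensions are proportional, and only finitely many are distinct, since $G_c$ preserves each of them and has finitely many orbits of edges. Let $\ell$ be the largest. This choice is preserved by every commensuration. Hence so are the ratios $\ell(e)/\lambda(e)$ and the densities $d^\ell_\eps$ for edge colors $\eps$ at $\gamma\cup\iota\gamma$. This gives (E2) and (E4) for these edge colors.

Now suppose all neighbors of $\gamma$ are surface vertices. Choose finitely many commensurations $g_1,\dots,g_k$ so that, for any two $G$-orbits of vertices of the same color, some $g_j$ takes a vertex of the first orbit into the second. Let $A=\frac1k\sum_jA_{g_j}$. On the invariant length functions supported on $\gamma\cup\iota\gamma$, the operator $A$ is a rational matrix with strictly positive entries. By the Perron--Frobenius theorem, it has a simple eigenvalue $t>0$ with an eigenvector $\ell$ whose values are positive real numbers.

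Let $\eps$ be an edge color at $\gamma\cup\iota\gamma$, with surface end $\sigma$. Every vertex of $\sigma$ meets an edge of color $\eps$, so $d^\ell_\eps$ is strictly positive on $\sigma$. By Lemma \ref{average}, $Ad^\ell_\eps=t\,d^\ell_\eps$. On $G\bs\sigma$, the operator $A$ is a stochastic matrix with strictly positive entries, so its only strictly positive eigenvectors are the constants. Hence $d^\ell_\eps$ is constant, which is (E2), and $t=1$. Since $t$ is simple and rational, $\ell$ can be scaled to take rational values.
\end{proof}

\subsection{Common covers of vertex spaces}

Let $v_1$ and $v_2$ be vertices of the same color, with stabilizers $G_{v_1}$ and $G_{v_2}$. A {\it piece} over $(v_1,v_2)$ consists of an isomorphism $\phi:K_1\to K_2$ between finite-index subgroups $K_i\leq G_{v_i}$ and a bijection between their boundary circles. We require that matched circles have the same color and length, and that their generators correspond under $\phi$ up to conjugacy. We regard two matched circles as one circle, which lies over a pair $(e_1,e_2)$ with $e_i\in G_{v_i}\bs E(v_i)$.

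A non-empty finite family of pieces is {\it uniform} if, for each edge color $\eps$, there is a constant $t_\eps$ so that the circles over any pair $(e_1,e_2)$ of color $\eps$ have total length $t_\eps\,\ell(e_1)\ell(e_2)$.

The following criterion will be used three times. Suppose all pieces in a family use the same $K_1$ and $K_2$, all circles of a given color have the same length, and the number of pieces matching a given circle of $K_1$ with a given circle of $K_2$ of the same color depends only on that color. Then the family is uniform. Indeed, by (\ref{degree}), within each color the number of circles of $K_i$ over $e_i$ is proportional to $\ell(e_i)$.

\begin{lemma}\label{rigidpieces} {\it Suppose a coloring satisfies {\rm (E3)}, and let $v_1$ and $v_2$ be rigid vertices of the same color. With lengths measured by $\lambda$, there is a uniform family of pieces over $(v_1,v_2)$. In particular, $d^\lambda_\eps(v_1)=d^\lambda_\eps(v_2)$ for all $\eps$.}
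\end{lemma}

\begin{proof}
Let $A\leq\Aut(v_1)$ be the subgroup that preserves the colors of edges. By (E3), $A$ is transitive on the edges of each color at $v_1$, and a color-preserving equivalence identifies $G_{v_2}$ with a subgroup of $A$.

If the groups are free, apply Theorem \ref{fins} to their actions on the tree of Theorem \ref{model}. The components of the common cover form a uniform family.

Otherwise, both groups have finite index in $A$ by Lemma \ref{discrete}. Choose a finite-index normal subgroup $K$ of $A$ contained in both. For one element $a$ of each coset of $K$ in $A$, take the piece given by conjugation by $a$ on $K$. The group $A/K$ permutes the boundary circles of each color transitively, so the criterion applies.

The last claim follows by computing both densities in a single piece.
\end{proof}

\begin{lemma}\label{pieces} {\it Suppose a coloring is equitable with respect to $\ell$, and let $v_1$ and $v_2$ be vertices of the same color. For sufficiently divisible $N$, there is a uniform family of pieces over $(v_1,v_2)$ in which every circle has length $N$.}
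\end{lemma}

\begin{proof}
{\it Cylinder vertices.} For sufficiently divisible $N$, choose subgroups $K_i=\la z_i\ra\times F_i$ of finite index in $G_{v_i}$, where $z_i$ has length $N$ and is the generator of every boundary circle. Let $n_i$ be the number of circles of $K_i$, and let $\beta=\beta(v_1)=\beta(v_2)$. If $\beta>0$, then both $F_i$ are trivial and $n_1=n_2=1/\beta$. If $\beta\leq0$, then both $F_i$ have subgroups of every finite index, so we may arrange $n_1=n_2$. In either case $\chi(F_1)=\chi(F_2)$, so there is an isomorphism $K_1\to K_2$ taking $z_1$ to $z_2$. By (E1), the two groups have equally many circles of each color. Every color-preserving bijection of the circles defines a piece. Take one piece for each bijection and apply the criterion.

{\it Surface vertices.} By (E2), the densities $d_\eps$ at $v_1$ and $v_2$ agree. By Corollary \ref{lengthN}, the oriented surface of $v_i$ has a finite cover $\Sigma_i$ in which every boundary component has length $N$. The number of components of color $\eps$ is $|\chi(\Sigma_i)|d_\eps/N$. Take $N>\sum_\eps d_\eps$. Then $\Sigma_i$ has fewer than $|\chi(\Sigma_i)|$ boundary components, so it has positive genus. It therefore has connected cyclic covers of every degree to which all boundary components lift homeomorphically. Passing to such covers, we may assume $\chi(\Sigma_1)=\chi(\Sigma_2)$.

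Now $\Sigma_1$ and $\Sigma_2$ have equally many boundary components of each color, and hence the same genus. Every color-preserving bijection of their boundary components is induced by an orientation-preserving homeomorphism, so it defines a piece. Take one piece for each bijection and apply the criterion.

{\it Rigid vertices.} By (E4), the family in Lemma \ref{rigidpieces} is also a uniform family of pieces with respect to $\ell$. For each piece, $\phi$ induces an equivariant bijection $E(v_1)\to E(v_2)$, since an edge at a rigid vertex is determined by any positive power of $z_e$. So restricting $\phi$ to a subgroup of index $k$ gives a new piece, and this multiplies the total length over each pair $(e_1,e_2)$ by $k$. By Corollary \ref{lengthN}, we can restrict the $j$th piece to a subgroup, of index $k_j$ say, whose circles all have length $N$. Taking $\prod_{i\neq j}k_i$ copies of the restricted piece gives a uniform family.
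\end{proof}

\subsection{Abstract commensurability classification}

For a color $x$ that appears in $\vT_i$, set
\[
L_i(x)=\frac1{|\chi(G_i)|}\sum_{y\in G_i\bs(x\cap\vT_i)}\ell(y).
\]
In an equitable coloring, $\ell_\eps(v)/\ell(v)$ depends only on $\eps$ and the color $\sigma$ of $v$. This follows from (E1), from (E2), or from (E4) and Lemma \ref{rigidpieces}, according to the kind of $v$. Summing over the orbits of color $\sigma$ gives
\begin{equation}\label{proportion}
\frac{\ell_\eps(v)}{\ell(v)}=\frac{L_i(\eps)}{L_i(\sigma)}\qquad\text{for $v\in\sigma\cap\vT_i$ and $\eps$ incident to $\sigma$.}
\end{equation}

\begin{prop}\label{gluing} {\it Suppose that $x_1$ in $\vT_1$ and $x_2$ in $\vT_2$ have the same color in an equitable coloring of $\vT_1\sqcup\vT_2$. Then some commensuration from $G_1$ to $G_2$ takes $x_1$ to $x_2$.}
\end{prop}

\begin{proof}
Vertices of the same color meet edges of the same colors, so we may assume $x_1$ and $x_2$ are edges. For each pair of orbits of vertices of the same color, with representatives $v_1\in\vT_1$ and $v_2\in\vT_2$, take a family from Lemma \ref{pieces}. There are finitely many pairs, so we may use the same $N$ for all of them.

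{\it Weights.} Consider the family over $(v_1,v_2)$, where $v_i$ has color $\sigma$. Let $D$ be the sum of the indices $[G_{v_1}:K_1]$ over its pieces. Summing over $e_2$ in the definition of a uniform family and using (\ref{degree}) gives $t_\eps\,\ell_\eps(v_2)=D$. Give each piece in the family the positive rational weight
\[
\frac{\ell(v_2)}{D\,L_2(\sigma)}.
\]
By (\ref{proportion}), the weighted total length of the circles over a pair $(e_1,e_2)$ of color $\eps$ is then
\begin{equation}\label{mu}
\mu(e_1,e_2)=\frac{\ell(e_1)\ell(e_2)}{L_2(\eps)}.
\end{equation}
Each pair of edge orbits of the same color occurs in exactly two families: one at its cylinder ends and one at its other ends. Formula (\ref{mu}) gives the same value for both. Also $\mu(\iota e_1,\iota e_2)=\mu(e_1,e_2)$.

{\it Matching.} Let $X_i$ be a graph of spaces for the action of $G_i$ on the unoriented tree $T_i$, with circles as edge spaces. A piece determines a finite cover of a vertex space of $X_1$, a finite cover of a vertex space of $X_2$, and a bijection between the elevations of the incident edge spaces to these covers. For a cylinder or surface piece, the elevations correspond to the boundary circles. For a rigid piece, they correspond to the pairs of boundary circles exchanged by $\iota$.

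Each elevation has a {\it type} $\{(e_1,e_2),(\iota e_1,\iota e_2)\}$, whose two elements are distinct and record its two orientations. The weighted total length of the elevations of this type is $2\mu(e_1,e_2)$ on the cylinder pieces. On the remaining pieces, it is $2\mu(e_1,e_2)$ if the other ends of the $e_i$ are surface vertices, and $\mu(e_1,e_2)$ if they are rigid. Double the weights of all rigid pieces, and clear denominators. Take as many copies of each piece as its weight. All elevations have length $N$, so each type now occurs equally often on the cylinder pieces and on the remaining pieces. For each type, choose a bijection between these two sets of elevations.

{\it Gluing.} Choose an element $(e_1,e_2)$ of each type, and orient the elevations of that type accordingly. Two matched elevations both cover the edge space of $e_i$ with degree $N/\ell(e_i)$. So we may join them by an annulus that covers the corresponding annulus of $X_i$. Doing so for all matched pairs produces finite covers $\widehat X_i\to X_i$ for $i=1,2$.

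The spaces $\widehat X_1$ and $\widehat X_2$ are graphs of spaces over the same graph. The isomorphisms $\phi$ identify their vertex groups, the chosen orientations identify their edge groups, and the edge maps correspond up to conjugacy. Thus the two graphs of groups are isomorphic.

Finally, $\mu(x_1,x_2)>0$, so some annulus has the type of $(x_1,x_2)$. Take the components containing it, with base points on it chosen so that it lifts to $x_i$. We obtain an isomorphism between finite-index subgroups of $G_1$ and $G_2$, together with an equivariant isomorphism $T_1\to T_2$ that takes $x_1$ to $x_2$ and respects their orientations. By Proposition \ref{jsj}, this is the isomorphism induced by the commensuration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}]
The commensurator coloring of $\vT$ is equitable by Proposition \ref{commequitable}. Given any equitable coloring of $\vT$, use it on both copies of $\vT\sqcup\vT$. Proposition \ref{gluing} then shows that it refines the commensurator coloring. This proves the first assertion.

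(a)$\Rightarrow$(b). A commensuration from $G_1$ to $G_2$ carries one commensurator coloring to the other. It preserves $\beta$ and $p_\eps$, and it induces equivalences between rigid vertices. It also preserves $\omega$, since passing to a finite-index subgroup multiplies both $\chi(G)$ and the sum in Definition \ref{invariant} by the index.

(b)$\Rightarrow$(c). Use the isomorphism to identify the colors of $\vT_1$ and $\vT_2$. The resulting coloring of $\vT_1\sqcup\vT_2$ satisfies (E1) and (E3). Choose $\ell$ on each $\vT_i$ so that (E2) and (E4) hold there. These conditions persist if $\ell$ is multiplied by a positive rational constant on $(\gamma\cup\iota\gamma)\cap\vT_i$, for a cylinder color $\gamma$. Since $L_i(\gamma)=L_i(\iota\gamma)$, we may assume $L_i(\gamma)=1$ for all $\gamma$ and $i$.

Let $\eps$ be an edge color with ends $\gamma$ and $\sigma$. Then $L_i(\eps)=p_\eps(\gamma)$. The density $d_\eps^\ell$ is constant on $\sigma\cap\vT_i$, by (E2) or by (E4) and Lemma \ref{rigidpieces}. Summing over the orbits in $\sigma\cap\vT_i$ shows that its value is
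\begin{equation}\label{density}
d^\ell_\eps=\frac{p_\eps(\gamma)}{\omega(\sigma)},
\end{equation}
which is independent of $i$. This proves (E2) on the union. If $\sigma$ is rigid, then $d^\lambda_\eps$ is independent of $i$ by Lemma \ref{rigidpieces}. On $\eps\cap\vT_i$, the ratio $\ell(e)/\lambda(e)$ equals $d^\ell_\eps/d^\lambda_\eps$, so (E4) holds on the union as well.

(c)$\Rightarrow$(a). This follows from Proposition \ref{gluing}.
\end{proof}

\section{Analysis of the abstract commensurability classes}

\subsection{Computing the invariant}

Suppose $G\in\cB_1$ has no rigid vertices. We describe $G$ by the finite graph $G\bs T$, the Euler characteristics of its surfaces, the numbers $\beta(v)$, and the values on edges of one positive invariant length function. All numbers are written in binary.

A coloring of the vertices of $G\bs T$ {\it induces} a coloring of $\vT$: ignore orientations, and color each edge by the pair of colors of its ends. For such a coloring, the numbers $p_\eps$ and $d^\ell_\eps$ can be computed in $G\bs T$.

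\begin{thm}\label{algorithm} {\it If $G\in\cB_1$ has no rigid vertices, its coarsest equitable coloring is induced by a coloring of the vertices of $G\bs T$ and can be computed in polynomial time. Abstract commensurability of two such groups can be decided in polynomial time.}
\end{thm}

\begin{proof}
Start with one color for the cylinder vertices and one for the surface vertices. We refine the coloring in rounds, keeping each color invariant under all commensurations. Each round either splits a color or stops.

If (E1) fails, split the cylinder colors according to the values of $\beta$ and the $p_\eps$. These values are invariant under commensurations.

Suppose (E1) holds. Let $P$ be the compact polytope of non-negative real invariant length functions with $\sum_{v\in G\bs\gamma}\ell(v)=1$ for every cylinder color $\gamma$. Let $\eps$ be an edge color with ends $\gamma$ and $\sigma$. For $\ell\in P$, the mean of $d^\ell_\eps$ on $G\bs\sigma$, weighted by $|\chi(G_v)|$, is
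\[
\rho_\eps=p_\eps(\gamma)\Big/\sum_{v\in G\bs\sigma}|\chi(G_v)|,
\]
which does not depend on $\ell$. Define
\[
t=\min_{\ell\in P}\ \max_{\eps,\,v}\ \big(d^\ell_\eps(v)-\rho_\eps\big)\geq0,
\]
where $v$ ranges over the surface color incident to $\eps$. Let $P_0$ be the polytope of minimizers. By Lemma \ref{average}, each $A_g$ preserves the total length of each edge color, so it preserves $P$. It replaces densities by averages of densities, so it also preserves $P_0$.

Suppose $t>0$. Let $U_\eps$ be the set of $v$ for which $d^\ell_\eps(v)=\rho_\eps+t$ for all $\ell\in P_0$. Some $U_\eps$ is non-empty, since otherwise an average of elements of $P_0$ would have a smaller maximum. This $U_\eps$ is not a whole color, since the mean density is $\rho_\eps$. Let $v\in U_\eps$ and $\ell\in P_0$. Then $\rho_\eps+t=d_\eps^{A_g\ell}(v)$ is an average of numbers that are at most $\rho_\eps+t$, one of which is $d^\ell_\eps(gv)$. Hence $gv\in U_\eps$. So $U_\eps$ is invariant under commensurations, and we split it off as a new color.

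Suppose $t=0$. Then all densities are constant on colors for every $\ell\in P_0$. Let $U$ be the set of cylinder vertices on which every $\ell\in P_0$ vanishes. If $A_g\ell$ vanishes at $v$, then $\ell$ vanishes at $gv$, so $U$ is invariant under commensurations. By the definition of $P$, it contains no whole color. If $U$ is non-empty, use it to split the colors. If $U$ is empty, the average of the vertices of $P_0$ is a positive length function satisfying (E2), and we stop.

The number of rounds is at most the number of vertices of $G\bs T$. Each round solves polynomially many linear programs of polynomial size, which takes polynomial time \cite{khachiyan}. The final coloring is equitable, so it refines the commensurator coloring. Its colors are invariant under commensurations, so the two colorings coincide.

It remains to compare two groups. Partition the vertices of $\cM(G_1)\sqcup\cM(G_2)$ by kind and by $\beta$. Refine the partition repeatedly, separating two cylinder vertices if their sums of $p_\eps$ over the edges to some class differ, and two surface vertices if their sums of $p_\eps/\omega$ over the edges to some class differ. This takes polynomial time. Vertices that correspond under an isomorphism $\cM(G_1)\cong\cM(G_2)$ are never separated. Conversely, by (\ref{density}), the final partition induces an equitable coloring of $\vT_1\sqcup\vT_2$. So, by Theorem \ref{classification}, the groups are abstractly commensurable if and only if some class meets both graphs.
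\end{proof}

\subsection{Amalgams of surfaces}

To identify the tree $T$ in examples, we use the characterization of JSJ decompositions in \cite[Section 2]{cashenmartin}. It implies that a minimal cyclic splitting is a JSJ splitting if every vertex group is cyclic or as in Proposition \ref{jsj}(2), and every cylinder contains at least three vertices of the latter kind.

\begin{corollary}\label{amalgams} {\it Every surface amalgam $X$ has a unique coarsest equitable coloring. Let $(m_{ij})$ be its matrix, and let $w_j$ be the fraction of $\chi(X)$ carried by the surfaces of color $j$. Two surface amalgams have abstractly commensurable fundamental groups if and only if, up to reindexing, they have the same $(m_{ij})$ and $(w_j)$. This can be decided in polynomial time.}
\end{corollary}

\begin{proof}
The cylinder vertices of $\pi_1(X)\bs T$ are the branch curves, the surface vertices are the surfaces, and there are no rigid vertices. For an induced coloring, conditions (i) and (ii) of the introduction are (E1) and (E2). Real lengths in (ii) can be replaced by rational ones, since the condition is a rational linear system. By Theorem \ref{algorithm}, the coarsest equitable coloring of $\vT$ is induced, so it gives the coarsest equitable coloring of $X$. The graph $\cM(\pi_1(X))$ has an edge $ij$ whenever $m_{ij}>0$. Its labels are
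\[
\beta(i)=\frac1{\sum_jm_{ij}},\qquad p_{ij}=\beta(i)\,m_{ij},\qquad \omega(j)=2w_j,
\]
where the factor $2$ comes from the two orientations. Apply Theorems \ref{classification} and \ref{algorithm}.
\end{proof}

Recall the measure $\nu_G$ associated in the introduction to $G=\pi_1(S)*_{\la a^m=b^n\ra}\pi_1(S')$.

\begin{corollary}\label{powers} {\it Two groups $G$ and $G'$ of this form are abstractly commensurable if and only if a dilation $x\mapsto tx$ with $t>0$ carries $\nu_G$ to $\nu_{G'}$.}
\end{corollary}

\begin{proof}
The splitting of $G$ with vertex groups $\la a\ra$, $\la b\ra$, and the groups of the complementary subsurfaces is a JSJ splitting. So $G\bs T$ has no rigid vertex and one cylinder vertex $c$, with group $C=\la a,b\mid a^m=b^n\ra$. There are four edges, two with group $\la a\ra$ and two with group $\la b\ra$.

Let $z=a^m$, and let $\la z\ra\times F$ have index $k$ in $C$. Then $F$ has index $k$ in $\Z/m\Z*\Z/n\Z$, so $\chi(F)=k(\frac1m+\frac1n-1)$. The number of boundary circles is $k(\frac2m+\frac2n)=k|\nu_G|$, where $|\nu_G|$ is the total mass. Thus
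\[
\beta(c)=\frac12-\frac1{|\nu_G|}.
\]
Invariant length functions are unique up to scale. If $\ell(z)=1$, the four edges have lengths $\frac1m,\frac1m,\frac1n,\frac1n$, and the ratios $r(v)=|\chi(G_v)|/\ell(v)$ at their surface ends are $mk_1,mk_2,nk_3,nk_4$. So $\nu_G/|\nu_G|$ is the distribution of $r$ over the edges at $c$, weighted by length. Rescaling $\ell$ dilates this distribution.

If $G$ and $G'$ are abstractly commensurable, there is an equitable coloring in which their trees share a cylinder color. By (E2), the color of an edge determines $r$ at its surface end. By (E1), the two distributions agree for the lengths in this coloring, and so do the total masses.

Conversely, suppose a dilation carries $\nu_G$ to $\nu_{G'}$. Its factor is rational, so we can choose positive lengths for which the two distributions agree. Give all cylinder vertices one color, and color the surface vertices and their edges by the value of $r$. This coloring is equitable, so Theorem \ref{classification} applies.
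\end{proof}

\begin{example}
Let $S_g$ be the closed orientable surface of genus $g$, and take all curves to be non-separating. The groups $\pi_1(S_2)*_{\la a^4=b^4\ra}\pi_1(S_2)$ and $\pi_1(S_3)*_{\la a^3=b^6\ra}\pi_1(S_2)$ have measures $\delta_4$ and $\delta_6$, so they are abstractly commensurable. In general, $\frac1m+\frac1n$ is a commensurability invariant, but the pair $\{m,n\}$ is not.
\end{example}

\subsection{Groups with infinitely many ends}

Let $G\in\cB$ have infinitely many ends, with Grushko decomposition $G=A_1*\dots*A_k*F_r$. The factors $A_j$ are one-ended groups in $\cB$. Their commensurability classes are the three exceptional ones and those described by Theorem \ref{classification}. Set $s(G)=k+r-1\geq1$. For a commensurability class $\cA$ of one-ended groups, set $\chi_\cA(G)=\sum_{A_j\in\cA}\chi(A_j)$.

The next theorem follows the pattern of the results of Whyte \cite{whyte} for free products of surface groups and of Behrstock--Januszkiewicz--Neumann \cite{bjn} for free products of abelian groups.

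\begin{thm}\label{freeproducts} {\it Groups $G,G'\in\cB$ with infinitely many ends are abstractly commensurable if and only if their one-ended factors represent the same set of commensurability classes, and for each of these classes $\cA$,
\[
\frac{\chi_\cA(G)}{s(G)}=\frac{\chi_\cA(G')}{s(G')}.
\]}
\end{thm}

\begin{proof}
By the Kurosh subgroup theorem, passing to a subgroup of index $n$ preserves the set of classes and multiplies each $\chi_\cA$ by $n$. It also multiplies $s(G)=\sum_\cA\chi_\cA(G)-\chi(G)$ by $n$. So the conditions are necessary.

Suppose they hold. For each class $\cA$, choose a group $B_\cA$ with a finite-index embedding in every factor of $G$ and $G'$ that lies in $\cA$. If $\chi(B_\cA)=0$, choose $B_\cA$ of the form $\Z\times F$. Let $d_j$ be the index of the embedding in $A_j$, and define $d_j'$ and $k'$ similarly for $G'$. Each $B_\cA$ is the fundamental group of a finite aspherical $2$-complex with $\chi\leq0$, so it surjects onto $\Z$. Hence we may assume all $d_j\geq k$ and all $d'_j\geq k'$. We claim we may also assume
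\begin{equation}\label{ratio}
\frac1{s(G)}\sum_{A_j\in\cA}\frac1{d_j}=\frac1{s(G')}\sum_{A'_j\in\cA}\frac1{d'_j}.
\end{equation}
If $\chi(B_\cA)\neq0$, this is the hypothesis divided by $\chi(B_\cA)$. Otherwise, $B_\cA$ embeds in itself with every finite index, so we can multiply the $d_j$ in this class by one integer and the $d_j'$ by another to obtain (\ref{ratio}).

Realize $G$ by a rose with $r$ petals, joined by arcs to spaces with fundamental groups $A_j$. Let $n$ be a common multiple of the $d_j$. Take $n/d_j$ copies of the chosen degree $d_j$ cover of the $j$th space, and join these by lifts of the arcs to $n$ copies of the rose. A component of this cover gives a finite-index subgroup $H\leq G$ that is the free product of a free group and $n_\cA$ copies of each $B_\cA$, where $n_\cA/s(H)$ equals the left side of (\ref{ratio}).

Since $\sum_j1/d_j\leq1$, we have $\sum_\cA n_\cA\leq s(H)$, so the free factor is non-trivial. Thus $H$ has a surjection onto $\Z$ that kills the one-ended factors. The preimage of $q\Z$ has the same form as $H$, with $s(H)$ and all $n_\cA$ multiplied by $q$. Construct $H'\leq G'$ in the same way, and pass to such subgroups so that $s(H)=s(H')$. By (\ref{ratio}), the numbers $n_\cA$ then agree, and so do the free ranks. Hence $H\cong H'$.
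\end{proof}

\end{document}
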